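\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Csr}{\mathrm{C}^*_{\mathrm r}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prim}{Prim}
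\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\HH}{HH}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\title{The Mackey analogy as a stratified Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Afgoustidis and Clare showed that the Mackey bijection between the tempered duals of a real reductive group and of its Cartan motion group comes from a stratified equivalence. We extend their theorem to all $(\g,K)$-modules, and replace bijections of spectra by Morita equivalences. The Hecke algebras of both groups map to a single algebra, analogous to Lusztig's asymptotic Hecke algebra, and both maps are Morita equivalences on every stratum. This answers a question of Gaudillot-Estrada, and implies that the two Hecke algebras have the same Hochschild homology. We also show that on each stratum, the Mackey embedding of C*-algebras is an isomorphism onto a full hereditary subalgebra.
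\end{abstract}

\section*{Introduction}

A real reductive group $G$, with maximal compact subgroup $K$ and Cartan decomposition $\g=\fk\oplus\fp$, degenerates to the motion group $G_0=K\ltimes\fp_\R$. The Mackey bijection \cite{Af21} matches the irreducible representations of the two groups and preserves lowest $K$-types. This paper asks how much of the convolution algebras, beyond their spectra, survives the degeneration. We first review what is known.

\paragraph*{The tempered picture.} Clare, Higson and Rom\'an \cite{CHR} lifted the bijection to an embedding $\alpha\colon \Cs(G_0)\to\Csr(G)$. Afgoustidis and Clare \cite{AC} filtered both algebras by the height of lowest $K$-types, and proved that $\alpha$ is a \emph{stratified equivalence morphism}: it respects the filtrations, and on each subquotient it sets up a bijection of primitive ideals. By a separate argument they showed that these bijections are homeomorphisms, and they left open whether this is automatic for $\Cs$-algebras. Their model was the $p$-adic theory \cite{Lu,BN,ABPS}, in which an affine Hecke algebra and the group algebra of its Weyl group both map to Lusztig's asymptotic algebra by stratified equivalence morphisms.

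\paragraph*{The admissible picture.} The Hecke algebras $\cH_1$ of $(\g,K)$ and $\cH_0$ of $(\g_0,K)$ are two fibres of a $\C[t]$-algebra $\cH$, again filtered by height. Following work of Higson on complex groups \cite{Hi}, Gaudillot-Estrada \cite{GE} recently mapped a corner of each subquotient of $\cH$ to a constant family $B[t]$, and proved that this map induces a homeomorphism of primitive spectra. He deduced that the admissible Mackey bijection is a piecewise homeomorphism, and that the truncations of $\cH_0$ and $\cH_1$ to $K$-types of bounded height have the same periodic cyclic homology. He noted that his map is an isomorphism for $\mathrm{SL}(2,\R)$, and left the general case open.

\paragraph*{Our results.} Let $\sigma$ run over the conjugacy classes of discrete series representations of cuspidal Levi subgroups. Attached to $\sigma$ are a space $\fa_\sigma^*$ of complex parameters, a reflection group $W^0_\sigma$, and an $R$-group $R_\sigma$ acting on the affine space $X_\sigma=\fa_\sigma^*/W_\sigma^0$. We say that an algebra homomorphism is a \emph{Morita morphism} if it takes some full idempotent to a full idempotent, and is bijective between the corresponding corners.

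\begin{theorema}
There exist an algebra $\cJ=\bigoplus_\sigma\cJ_\sigma$, with $\cJ_\sigma$ Morita equivalent to $\C[X_\sigma]\rtimes R_\sigma$, and a morphism of $\C[t]$-algebras $\Phi\colon\cH\to\cJ[t]$, with the following property. For every $z\in\C$ the specialization $\Phi_z\colon\cH_z\to\cJ$ is a stratified equivalence morphism for the filtrations by height, and it induces a Morita morphism on every subquotient.
\end{theorema}

This gives a diagram $\cH_0\to\cJ\leftarrow\cH_1$ as in the $p$-adic theory. The resulting bijection of admissible duals extends the tempered Mackey bijection. The main step is Theorem~\ref{th-height}, which shows that the corners studied in \cite{GE} are \emph{isomorphic} to $B[t]$ for every $G$.

Spectrum-preserving morphisms, such as $\C[x]/(x^2)\to\C$, can change Hochschild homology. Our morphisms do not.

\begin{theoremb}
Each $\Phi_z$ induces isomorphisms in Hochschild, cyclic and periodic cyclic homology. In particular, writing $\Omega^n$ for algebraic differential forms,
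\[ \HH_n(\cH_0)\;\simeq\;\HH_n(\cH_1)\;\simeq\;\bigoplus_\sigma\ \bigoplus_{w\in R_\sigma}\Omega^n(X_\sigma^w)^{R_\sigma}. \]
\end{theoremb}

This is a counterpart of Solleveld's theorem on affine Hecke algebras \cite{So}. Finally, we sharpen the theorem of Afgoustidis and Clare in its original setting.

\begin{theoremc}
For each of the two pairs of lowest $K$-type filtrations in \cite{AC}, the Mackey embedding maps every subquotient of $\Cs(G_0)$ isomorphically onto a full hereditary subalgebra of the corresponding subquotient of $\Csr(G)$.
\end{theoremc}

We also show that every spectrum-preserving morphism of $\Cs$-algebras induces a homeomorphism (Proposition~\ref{prop-automatic}).

\paragraph*{Sources of the method.} The heart of the paper is a vanishing theorem for $K$-equivariant modules over $S(\fp)$. Its proof uses a polytope, a Koszul complex and Bott's theorem. This technique is taken from \v{S}penko and Van den Bergh \cite{SVdB}; we apply it with a polytope that reproduces Vogan's parametrization of $K$-types \cite{Vo}. Closely related modules appear in \cite{AV} and, with vanishing theorems coming from Hodge theory, in \cite{DV}. At $t=1$ we rely on a theorem of Delorme \cite{De84}. The analogous subquotients of the Paley--Wiener and Casselman algebras of $G$ were described in \cite{De05,Br}. Letting an algebra act on its standard bimodules to define $\Phi$ follows Lusztig \cite{Lu}; see also \cite{KX}.

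\paragraph*{Organization of the paper.} Section~\ref{sec-prelim} states the results we take from the literature. Section~\ref{sec-motion} treats the motion group, and Section~\ref{sec-deformation} propagates the conclusions along the deformation. Theorems~A and~B are proved in Section~\ref{sec-asymptotic}. Section~\ref{sec-cstar}, on Theorem~C, is independent of Sections \ref{sec-motion}--\ref{sec-asymptotic}.

\section{Lowest $K$-types and the Mackey deformation}\label{sec-prelim}

The group $G$ consists of the real points of a connected reductive algebraic group over $\R$. Lie algebras are complexified unless they carry a subscript $\R$. All inner products come from a fixed invariant form which is positive on $\fp_\R$ and negative on $\fk_\R$. We put $S=S(\fp)=\C[\fp^*]$ and $Z=S^K$.

\subsection{Height and level of a $K$-type}

Fix a maximal torus $T$ of the identity component $K^\circ$, and a positive system for $(\fk,\ft)$ with half-sum $\rho_K$ and Weyl group $W_K$. For a dominant weight $\mu$, let $V_\mu$ be the irreducible $K^\circ$-module with highest weight $\mu$, and set $\hat\mu=\mu+2\rho_K$. The \emph{height} of $\mu$ is $\hgt(\mu)=\|\hat\mu\|$. Lowest $K$-types are those of minimal height.

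Let $\Sigma$ be the multiset of nonzero weights of $T$ in $\g$. Consider the polytope
\[ \Pi=\Big\{\ \sum_{\beta\in\Sigma}c_\beta\beta\ :\ 0\le c_\beta\le\tfrac12\ \Big\}\subset i\ft_\R^* \]
and its support function $\psi(x)=\max_{y\in\Pi}\scal{x}{y}=\frac12\sum_{\beta}\max(0,\scal{x}{\beta})$. Let $y(\mu)$ be the point of $\Pi$ nearest to $\hat\mu$, and set
\[ \lambda(\mu)=\hat\mu-y(\mu),\qquad \ell(\mu)=\|\lambda(\mu)\|. \]
We call $\ell(\mu)$ the \emph{level} of $\mu$. All highest weights of a $K$-type have the same height and the same level, so both notions make sense on $\widehat K$. Only finitely many $K$-types have height, or level, below a given bound.

The nearest point is characterized by
\begin{equation}\label{eq-nearest} \scal{\lambda(\mu)}{y(\mu)}=\psi(\lambda(\mu)).\end{equation}
Since $\psi(x)\ge\scal{x}{y(\mu)}$ for all $x$, it follows that
\begin{equation}\label{eq-max}
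\scal{x}{\hat\mu}-\psi(x)-\tfrac12\|x\|^2\le\tfrac12\ell(\mu)^2,\qquad\text{with equality exactly for } x=\lambda(\mu).
\end{equation}

\begin{lemma}\label{lem-level}
Let $\mu,\gamma$ be dominant weights, and $\lambda=\lambda(\mu)$. Then $\lambda$ is dominant. If $\scal{\lambda}{\gamma}\ge\scal{\lambda}{\mu}$ then $\ell(\gamma)\ge\ell(\mu)$, and if the first inequality is strict then so is the second.
\end{lemma}

\begin{proof}
Replacing $x$ by its dominant $W_K$-conjugate does not decrease the left-hand side of \eqref{eq-max}. So the unique maximizer is dominant. For the rest, apply \eqref{eq-max} to $\gamma$ and to $\mu$, with $x=\lambda$.
\end{proof}

\begin{remark}
The level is Vogan's lambda norm. Indeed $\Sigma$ is a possibly nonreduced root system whose Weyl group preserves multiplicities. As in the lemma, the maximizer therefore lies in a closed chamber for $\Sigma$ containing $\hat\mu$. On that chamber $\psi=\scal{\cdot}{\rho}$, where $\rho$ is the corresponding half-sum. Hence $\lambda(\mu)$ is the projection of $\hat\mu-\rho$ on the chamber, which is the description of Vogan's parameter in \cite[\S\S1--2]{SV}.
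\end{remark}

\begin{example}
For $\mathrm{SL}(2,\R)$ we have $\Pi=[-1,1]$, and the $K$-type $n$ has level $\max(|n|-1,0)$.
\end{example}

\subsection{Cuspidal principal series}

In each conjugacy class of pairs made of a cuspidal Levi subgroup $MA$ and a discrete series representation $\sigma$ of $M$, choose a representative with $MA$ stable under the Cartan involution, and choose a parabolic subgroup $MAN$. We refer to these data by the letter $\sigma$, and write $\fa_\sigma$ for the Lie algebra of $A$. For $\nu\in\fa_\sigma^*$, the $(\g,K)$-module $\pi_{\sigma,\nu}$ induced from $\sigma\otimes e^\nu$ is realized on the space $I_\sigma$ of $K$-finite vectors in $\Ind_{K\cap M}^K\sigma$. Its infinitesimal character is $\lambda_\sigma+\nu$, where $\lambda_\sigma$ is a Harish-Chandra parameter of $\sigma$.

Let $A(\sigma)$ be the set of lowest $K$-types of $I_\sigma$, let $\hgt(\sigma)$ be their height, and let $E_\sigma\subset I_\sigma$ be the sum of their isotypic components. Put $\ell(\sigma)=\|\lambda_\sigma\|$.

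\begin{theorem}[Vogan {\cite[Chapters 5--6]{Vo}}]\label{th-vogan}~
\begin{enumerate}[(a)]
\item The sets $A(\sigma)$ partition $\widehat K$, and each element of $A(\sigma)$ has multiplicity one in $I_\sigma$.
\item Every $K$-type $\gamma$ of $I_\sigma$ satisfies $\ell(\gamma)\ge\ell(\sigma)$, with equality if and only if $\gamma\in A(\sigma)$.
\item For every irreducible $(\g,K)$-module $Y$ there is a pair $(\sigma,\nu)$ such that $Y$ is a subquotient of $\pi_{\sigma,\nu}$ and contains an element of $A(\sigma)$. If $\nu$ is imaginary, every irreducible summand of $\pi_{\sigma,\nu}$ contains an element of $A(\sigma)$.
\end{enumerate}
\end{theorem}

Let $\cH(K)$ be the convolution algebra of $K$-finite functions on $K$, and let $\cH_1$ be the Hecke algebra of $(\g,K)$ \cite[Chapter I]{KV}. We write $e_\gamma$, $e_\sigma$, $e_{=r}$, $e_{<r}$ and $e_{\le r}$ for the central idempotents of $\cH(K)$ attached to a $K$-type $\gamma$, to $A(\sigma)$, and to the $K$-types of level $r$, $<r$ and $\le r$. Let $W_\sigma$ be the stabilizer of $\sigma$ in $N_K(\fa_\sigma)/Z_K(\fa_\sigma)$.

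\begin{theorem}[Delorme \cite{De84}; see also {\cite[\S1]{De05}, \cite[\S4]{Br}}]\label{th-delorme}
We have $W_\sigma=W^0_\sigma\rtimes R_\sigma$, where $W_\sigma^0$ is generated by reflections and $R_\sigma$ is an elementary abelian $2$-group. There is a bijection $\mu\mapsto\chi_\mu$ from $A(\sigma)$ to $\widehat{R}_\sigma$ with the following property. Let $W_\sigma$ act on the $\mu$-component of $E_\sigma$ through $\chi_\mu$. Then the functions $\nu\mapsto\pi_{\sigma,\nu}(h)|_{E_\sigma}$, for $h\in e_\sigma\cH_1e_\sigma$, are exactly the elements of
\[ B_\sigma=\big(\C[\fa_\sigma^*]\otimes\End E_\sigma\big)^{W_\sigma}. \]
\end{theorem}

The algebra $B_\sigma$ is graded by degree in $\nu$, and $\C[X_\sigma]=\C[\fa_\sigma^*]^{W_\sigma^0}$ is a polynomial ring. Choose a projection $p\in B_\sigma$ of degree zero which has rank one on each $K$-type of $E_\sigma$. Then $pE_\sigma$ is the regular representation of $R_\sigma$, so that
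\begin{equation}\label{eq-skew} B_\sigma pB_\sigma=B_\sigma\qquad\text{and}\qquad pB_\sigma p\simeq\C[X_\sigma]\rtimes R_\sigma .\end{equation}
The isomorphism is graded, and is the identity on $\C[X_\sigma]^{R_\sigma}$.

\subsection{The deformation of the Hecke algebra}

Equip $\g[t]$ with the bracket obtained by multiplying $[\fp,\fp]\to\fk$ by $t^2$. Let $\cH$ be the Hecke algebra of this pair over $\C[t]$ (see \cite[\S1]{GE}), and set $\cH_z=\cH/(t-z)\cH$. As a $\C[t]$-module, $\cH\simeq S[t]\otimes\cH(K)$. It is graded, with $\fp$ and $t$ in degree one. It has a conjugate-linear anti-involution $*$, given by $k^*=k^{-1}$, $X^*=-\overline X$ and $t^*=t$, which fixes every $e_\gamma$. All modules are assumed nondegenerate. Thus an $\cH_0$-module is an $S$-module with a compatible locally finite action of $K$.

For $X\in\fp$ we have $\pi_{\sigma,\nu}(X)=\pi_{\sigma,0}(X)+m_X(\nu)$, where $m_X(\nu)$ is multiplication by the function $k\mapsto(k\cdot\nu)(X)$. Therefore
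\[ X\longmapsto t\,\pi_{\sigma,0}(X)+m_X(\nu) \]
defines a graded representation $\boldsymbol\pi_\sigma$ of $\cH$ on $\C[\fa^*_\sigma][t]\otimes I_\sigma$. The relations hold for $t\neq0$, where the formula gives $t\,\pi_{\sigma,\nu/t}(X)$, and hence for all $t$. At $t=0$ we obtain the representation $\pi^0_{\sigma,\nu}$ of $G_0$ induced from the representation $\sigma|_{K\cap M}\otimes e^\nu$ of $(K\cap M)\ltimes\fp_\R$.

The irreducible unitary representations of $G_0$ are the $\varrho_{\xi,\tau}=\Ind_{K_\xi\ltimes\fp_\R}^{G_0}(\tau\otimes e^\xi)$, for $\xi\in i\fp_\R^*$ and $\tau\in\widehat{K_\xi}$. Let $\cM$ denote the Mackey bijection from $\widehat{G_0}$ to the tempered dual of $G$.

\begin{lemma}\label{lem-mackey}
For $\varrho\in\widehat{G_0}$ there are $\sigma$ and an imaginary $\nu$ such that $\varrho$ is a summand of $\pi^0_{\sigma,\nu}$ and $\cM(\varrho)$ is a summand of $\pi_{\sigma,\nu}$. Both have the same lowest $K$-types, and these belong to $A(\sigma)$.
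\end{lemma}

\begin{proof}
Write $\varrho=\varrho_{\xi,\tau}$. By construction \cite[\S3]{Af21}, $\cM(\varrho)$ is parabolically induced from $V\otimes e^\xi$. Here $V$ is a representation of $Z_G(\xi)$ that contains $\tau$, and is a summand of a representation induced from some $\sigma\otimes1$ on a cuspidal Levi subgroup of $Z_G(\xi)$. After conjugation by $K$ we may assume that $\sigma$ is one of our representatives; then $\xi\in\fa_\sigma^*$. Induction in stages, in $G$ and in $G_0$, gives the first assertion with $\nu=\xi$. The second follows from \cite[Proposition 4.1]{Af21} and Theorem~\ref{th-vogan}(c).
\end{proof}

We write $\cH^{<r}=\cH e_{<r}\cH$, and define $\cH^{\le r}$ and $\cH_z^{<r}$ similarly.

\section{A vanishing theorem for the motion group}\label{sec-motion}

Throughout this section $r$ is a fixed level, and \emph{module} means an $S$-module with a compatible locally finite action of $K^\circ$. A module is \emph{low} if it is generated by its $K^\circ$-types of level $<r$. It is \emph{high} if it has no such $K^\circ$-type. Quotients of low modules are low, subquotients of high modules are high, and a module which is both low and high is zero.

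\subsection{Standard modules}

Let $\mu$ be a dominant weight of level $r$, and let $\lambda=\lambda(\mu)$. We view $\lambda$ as the element of $\ft$ which acts on a weight $\beta$ by $\scal{\lambda}{\beta}$. Let $\Theta(\mu)$ be the largest low submodule of the projective module $P(\mu)=S\otimes V_\mu$, and set $\Delta(\mu)=P(\mu)/\Theta(\mu)$.

\begin{theorem}\label{th-vanishing}~
\begin{enumerate}[(a)]
\item We have $\Ext^i(\Theta(\mu),Y)=0$ for every high module $Y$ and every $i\ge0$.
\item There is an integer $d(\mu)$ such that every nonzero $\Hom_{K^\circ}(V_\gamma,\Delta(\mu))$ is a finitely generated Cohen--Macaulay $Z$-module of dimension $d(\mu)$.
\item Suppose $\ell(\gamma)=r$. Let $f\in\Hom_{K^\circ}(V_\gamma,P(\mu))$, viewed as a polynomial map from $\fp^*$ to $\Hom(V_\gamma,V_\mu)$. If $f(V_\gamma)\not\subset\Theta(\mu)$, then there are $\xi\in i\fp_\R^*$ and $v\in V_\gamma$ with
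\[ \lambda\cdot\xi=0,\qquad \lambda\cdot v=\scal{\lambda}{\mu}v,\qquad f(\xi)v\ne0 .\]
\end{enumerate}
\end{theorem}

Write $\g=\bar\fu\oplus\fl\oplus\fu$ according to the sign of the eigenvalues of $\lambda$. Subscripts $\fk$ and $\fp$ denote intersections with $\fk$ and $\fp$. Let $Q$ be the parabolic subgroup of $K^\circ_\C$ with Lie algebra $\fl_\fk+\bar\fu_\fk$, and let $L$ be its Levi factor. Let $U_\eta$ be the irreducible $Q$-module with highest weight $\eta$. In this subsection $\Ind$ denotes algebraic induction from $Q$ to $K_\C^\circ$.

\begin{lemma}\label{lem-bott}
Suppose $V_\gamma$ occurs in $\bR^i\Ind U_\eta$ for some $i$.
\begin{enumerate}[(a)]
\item If $\scal{\lambda}{\eta}\ge\scal{\lambda}{\mu}$, then $\ell(\gamma)\ge r$.
\item If $\eta=\mu-\sum_{\beta\in D}\beta$, where $D$ is a nonempty sub-multiset of the weights of $\fu_\fp$, then $\ell(\gamma)<r$.
\end{enumerate}
\end{lemma}

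\begin{proof}
By Bott's theorem, $w(\gamma+\rho_K)=\eta+\rho_K$ for some $w\in W_K$. Since $\lambda$ and $\gamma+\rho_K$ are dominant, $\scal{\lambda}{\gamma+\rho_K}\ge\scal{\lambda}{\eta+\rho_K}$. So (a) follows from Lemma~\ref{lem-level}.

For (b), note that $\eta+\rho_K$ is strictly dominant for $L$. Therefore $w\rho_K=\rho_K-\sum_{\beta\in D'}\beta$ for a set $D'$ of roots in $\fu_\fk$. It follows that
\[ w\hat\gamma=\lambda+y',\qquad\text{where}\quad y'=y(\mu)-\sum_{\beta\in D\sqcup D'}\beta. \]
Write $y(\mu)=\sum c_\beta\beta$ with $0\le c_\beta\le\frac12$. By \eqref{eq-nearest}, $c_\beta=\frac12$ on the weights of $\fu$ and $c_\beta=0$ on those of $\bar\fu$. Subtracting a weight $\beta$ of $\fu$ just replaces $\frac12\beta$ by $\frac12(-\beta)$ in this sum. Hence $y'\in\Pi$. Since $D$ is nonempty, $\scal{\lambda}{y'}<\psi(\lambda)$, so $y'$ is not the point of $\Pi$ nearest to $\lambda+y'$. As $\Pi$ is $W_K$-invariant, we get $\ell(\gamma)=\operatorname{dist}(\lambda+y',\Pi)<\|\lambda\|=r$.
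\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-vanishing}]
Consider the exact sequence of $Q$-equivariant $S$-modules
\[ 0\longrightarrow N'\longrightarrow S\otimes U_\mu\longrightarrow N\longrightarrow0,\qquad N=S(\fp/\bar\fu_\fp)\otimes U_\mu. \]
The eigenvalues of $\lambda$ on $N$ are at least $\scal{\lambda}{\mu}$. By Lemma~\ref{lem-bott}(a), every $\bR^i\Ind N$ is high.

Let $\mathcal D$ be the class of complexes of modules that are quasi-isomorphic to a bounded complex of low projective modules. It is a triangulated subcategory of the derived category. The top nonzero cohomology of an object of $\mathcal D$ is low. Indeed, a surjective last differential splits and can be removed, and otherwise its cokernel is low.

The module $N'$ has a Koszul resolution with terms $S\otimes\bigwedge^j\bar\fu_\fp\otimes U_\mu$, $j\ge1$. The highest weight of any composition factor $U_\eta$ of $\bigwedge^j\bar\fu_\fp\otimes U_\mu$ is the sum of $\mu$ and a weight of $\bigwedge^j\bar\fu_\fp$. So it is of the form considered in Lemma~\ref{lem-bott}(b). The tensor identity $\bR\Ind(S\otimes U_\eta)=S\otimes\bR\Ind U_\eta$ now shows that $\bR\Ind N'$ belongs to $\mathcal D$.

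Since $\bR\Ind(S\otimes U_\mu)=P(\mu)$, we have an exact sequence
\[ 0\to\Ind N'\to P(\mu)\to\Ind N\to\bR^1\Ind N'\to0 \]
and isomorphisms $\bR^i\Ind N\simeq\bR^{i+1}\Ind N'$ for $i\ge1$. Thus $\bR^i\Ind N'$ is high for all $i\ge1$. If one of these modules were nonzero, the last nonzero one would be both low and high. So they all vanish. Then $\Ind N'$ belongs to $\mathcal D$, hence is low, while the quotient $P(\mu)/\Ind N'=\Ind N$ is high. We conclude that
\begin{equation}\label{eq-vanishing}
\Theta(\mu)=\Ind N'\in\mathcal D,\qquad\Delta(\mu)=\Ind N,\qquad\bR^i\Ind N=0\quad(i>0).
\end{equation}
Part (a) follows, because there is no nonzero map from a low module to a high one.

For (b), put $Z_L=S(\fl_\fp)^L$. It is a polynomial ring, and it acts on $N$ by $Q$-endomorphisms. The action of $Z$ on $N$ factors through the restriction map $Z\to Z_L$, because invariants have $\lambda$-eigenvalue zero. This map is finite, by Chevalley's restriction theorem for $\g$ and for $\fl$. The spaces $\Hom_{K^\circ}(V_\gamma,\bR^i\Ind N)=\Ext_Q^i(V_\gamma,N)$ are the cohomology of the bounded $Z_L$-linear complex
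\[ \Hom_L\big(\textstyle\bigwedge^\bullet\bar\fu_\fk\otimes V_\gamma\,,\ S(\fl_\fp)\otimes S(\fu_\fp)\otimes U_\mu\big). \]
Comparing eigenvalues of $\lambda$ shows that only a finite-dimensional part of $S(\fu_\fp)$ contributes. By the Kostant--Rallis theorem \cite{KR}, $\Hom_L(F,S(\fl_\fp))$ is free of finite rank over $Z_L$ for every finite-dimensional $L$-module $F$. So the terms of the complex are free of finite rank. By \eqref{eq-vanishing} the complex is exact in positive degrees. Its cohomology in degree zero is therefore a finitely generated projective $Z_L$-module. This proves (b), with $d(\mu)=\dim Z_L$.

For (c), \eqref{eq-vanishing} and Frobenius reciprocity show that the composite $\bar f\colon V_\gamma\to S\otimes V_\mu\to N$ is nonzero. The eigenvalues of $\lambda$ are at most $\scal{\lambda}{\gamma}$ on $V_\gamma$, and at least $\scal{\lambda}{\mu}$ on $N$. So $\scal{\lambda}{\gamma}\ge\scal{\lambda}{\mu}$, and equality holds by Lemma~\ref{lem-level}. Hence there is an eigenvector $v$ for $\scal{\lambda}{\mu}$ such that $\bar f(v)$ is a nonzero element of $S(\fl_\fp)\otimes U_\mu$. This polynomial is nonzero at some imaginary point $\xi$ of $\fl_\fp^*$. Extend $\xi$ by zero on $\fu_\fp+\bar\fu_\fp$.
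\end{proof}

\subsection{Detection by unitary representations}

\begin{proposition}\label{prop-detect}
Let $h\in e_{=r}\cH_0e_{=r}$. If $\pi^0_{\sigma,\nu}(h)=0$ for all $\sigma$ of level $r$ and all $\nu$, then $h\in\cH_0^{<r}$.
\end{proposition}

\begin{proof}
We have $\cH_0e_{=r}=S\otimes E$, where $E=\cH(K)e_{=r}$. The largest low submodule of $S\otimes E$ is $\cH_0^{<r}e_{=r}$. Right multiplication by $h$ is given by a $K$-equivariant polynomial map $f\colon\fp^*\to\End E$.

Suppose $h\notin\cH_0^{<r}$. Decompose $E$ under $K^\circ$, and apply Theorem~\ref{th-vanishing}(c) to a suitable matrix entry of $f$. We obtain a weight $\mu$ of level $r$, a point $\xi\in i\fp_\R^*$ with $\lambda=\lambda(\mu)\in\fk_\xi$, and an eigenvector $v\in E$ of $\lambda$ for the eigenvalue $\scal{\lambda}{\mu}$, such that $f(\xi)v\neq0$. The isotypic projections for $K_\xi$ commute with $\lambda$ and with $f(\xi)$. So we may assume that $v$ is isotypic, say of type $\tau$.

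Put $\varrho=\varrho_{\xi,\tau}$. By Frobenius reciprocity,
\[ e_{=r}\varrho=\Hom_{\cH_0}(S\otimes E,\varrho)=\Hom_{K_\xi}(E,\tau), \]
and $h$ acts on this space by composition with $f(\xi)$. Therefore $\varrho(h)\ne0$.

Every $K$-type of $\varrho$ contains $\tau$, so $\scal{\lambda}{\mu}$ is an eigenvalue of $\lambda$ on it. One of its highest weights $\gamma$ then satisfies $\scal{\lambda}{\gamma}\ge\scal{\lambda}{\mu}$. By Lemma~\ref{lem-level}, all $K$-types of $\varrho$ have level $\ge r$. Since $e_{=r}\varrho\neq0$, their smallest level is $r$. By Lemma~\ref{lem-mackey} and Theorem~\ref{th-vogan}(b), $\varrho$ is a summand of some $\pi^0_{\sigma,\nu}$ with $\ell(\sigma)=r$. This contradicts the hypothesis.
\end{proof}

\section{The strata along the deformation}\label{sec-deformation}

All graded modules in this section are bounded below. We often use the graded Nakayama lemma. We also use the fact that such a module is free over $\C[t]$ if it has no $t$-torsion.

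\subsection{The filtration by level}

If $\ell(\sigma)=r$, then $\boldsymbol\pi_\sigma$ vanishes on $\cH^{<r}$, and $e_{=r}I_\sigma=E_\sigma$. We obtain a morphism of graded $\C[t]$-algebras
\[ \Gamma\colon e_{=r}(\cH/\cH^{<r})e_{=r}\longrightarrow\bigoplus_{\ell(\sigma)=r}\C[\fa_\sigma^*][t]\otimes\End E_\sigma. \]

\begin{theorem}\label{th-level}
The morphism $\Gamma$ is an isomorphism onto $\bigoplus_{\ell(\sigma)=r}B_\sigma[t]$.
\end{theorem}

\begin{proof}
If $h$ is homogeneous, then the value of $\Gamma(h)$ at $t=1$ lies in $\bigoplus B_\sigma$, by Theorem~\ref{th-delorme}. Since $B_\sigma$ is graded, $\Gamma(h)\in\bigoplus B_\sigma[t]$. Proposition~\ref{prop-detect} says:
\begin{equation}\label{eq-divisible} \text{if $\Gamma(h)$ is divisible by $t$, then so is $h$.}\end{equation}
A nonzero element of least degree in $\ker\Gamma$ would thus be of the form $th'$, with $h'\in\ker\Gamma$ of smaller degree. So $\Gamma$ is injective.

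Let $b\in B_\sigma$ be homogeneous. By Theorem~\ref{th-delorme} it comes from an element of $e_\sigma\cH_1e_\sigma$. Lift that element to a homogeneous $h\in e_\sigma\cH e_\sigma$. Then $\Gamma(h)=t^mb$ for some $m\ge0$. Applying \eqref{eq-divisible} $m$ times shows that $b$ is in the image.
\end{proof}

\subsection{Standard bimodules}

For $\sigma$ of level $r$, set
\[ \bD_\sigma=(\cH/\cH^{<r})e_\sigma,\qquad\Delta_\sigma=\bD_\sigma/t\bD_\sigma. \]
By Theorem~\ref{th-level}, $\bD_\sigma$ is an $(\cH,B_\sigma[t])$-bimodule, and $e_{=r}\bD_\sigma=e_\sigma\bD_\sigma=B_\sigma[t]$. As a module in the sense of Section~\ref{sec-motion}, $\Delta_\sigma$ is a finite direct sum of modules $\Delta(\mu)$, with $\mu$ running over the $K^\circ$-constituents of $\cH(K)e_\sigma$. Likewise $\cH_0^{<r}e_\sigma$ is the sum of the corresponding $\Theta(\mu)$.

\begin{proposition}\label{prop-standard}~
\begin{enumerate}[(a)]
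\item The module $\bD_\sigma$ is free over $\C[t]$. For every $z$, the module $\cH_z^{<r}e_\sigma$ has a resolution by direct sums of modules $\cH_ze_\gamma$ with $\ell(\gamma)<r$.
\item Each $e_\gamma\Delta_\sigma$ is a finitely generated projective right $B_\sigma$-module. There is an isomorphism of $(\cH(K),B_\sigma[t])$-bimodules $\bD_\sigma\simeq\Delta_\sigma[t]$ which is the identity on $e_\sigma\bD_\sigma=B_\sigma[t]$.
\item Every $K$-type of $\bD_\sigma$ occurs in $I_\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Put $\mathbf Y=\cH^{<r}e_\sigma$, and let $\mathcal T$ be the kernel of $t$ on $\bD_\sigma$. The snake lemma gives an exact sequence
\[ 0\longrightarrow\mathcal T\longrightarrow\mathbf Y/t\mathbf Y\longrightarrow\cH_0^{<r}e_\sigma\longrightarrow0. \]
The module $\mathcal T$ is high, so the sequence splits by Theorem~\ref{th-vanishing}(a). But $\mathbf Y/t\mathbf Y$ is low. Hence $\mathcal T=0$, and $\bD_\sigma$ is free over $\C[t]$.

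Consequently $\mathbf Y$ has the following property: it is graded, it has no $t$-torsion, and $\Ext^i(\mathbf Y/t\mathbf Y,Y)=0$ for all $i\ge0$ and all high $Y$. Consider any $\cH$-module with this property. By the case $i=0$ and Nakayama's lemma, it is a graded quotient of a sum of shifts of modules $\cH e_\gamma$ with $\ell(\gamma)<r$. The resulting short exact sequence remains exact modulo $t$, so the long exact sequence of $\Ext$ shows that the kernel has the property as well. Iterating, we obtain a resolution of $\mathbf Y$. All modules involved, and $\bD_\sigma$, are free over $\C[t]$. So this resolution specializes to a resolution of $\cH_z^{<r}e_\sigma$.

\smallskip
(b) The algebra $Z$ commutes with $\cH_0$. It therefore acts on $\Delta_\sigma$ through right multiplication by its image in $\C[\fa^*_\sigma]^{W_\sigma}\subset B_\sigma$, obtained by restricting polynomials to $\fa_\sigma^*$. The ring $\C[\fa_\sigma^*]$ is finite over this image.

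Let $\Delta(\mu)$ be a summand of $\Delta_\sigma$. Then $\Hom_{K^\circ}(V_\mu,\Delta(\mu))$ is nonzero, and is isomorphic to a $Z$-submodule of $e_{=r}\Delta_\sigma=B_\sigma$. Every nonzero $Z$-submodule of $B_\sigma$ has dimension $\dim\fa_\sigma$. Hence $d(\mu)=\dim\fa_\sigma$.

By Theorem~\ref{th-vanishing}(b), $e_\gamma\Delta_\sigma$ is zero or Cohen--Macaulay of dimension $\dim\fa_\sigma$ over $Z$. The same holds for its summand $e_\gamma\Delta_\sigma p$, with $p$ as in \eqref{eq-skew}. That summand is thus a graded maximal Cohen--Macaulay module over the polynomial ring $\C[X_\sigma]$, hence free. By averaging, it is projective over $\C[X_\sigma]\rtimes R_\sigma$. By \eqref{eq-skew}, $e_\gamma\Delta_\sigma$ is projective over $B_\sigma$.

Since $\cH(K)$ is semisimple, the map $\bD_\sigma\to\Delta_\sigma$ now has a graded $(\cH(K),B_\sigma)$-linear section. On $e_\sigma\Delta_\sigma$ we take it to be the inclusion $B_\sigma\subset B_\sigma[t]$. Its $\C[t]$-linear extension $\Delta_\sigma[t]\to\bD_\sigma$ is an isomorphism modulo $t$ between graded free $\C[t]$-modules. So it is an isomorphism.

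\smallskip
(c) Let $B_\sigma^+$ be the ideal of elements of positive degree. Consider the $(\g,K)$-module
\[ V=\bD_\sigma\big/\big((t-1)\bD_\sigma+\bD_\sigma B^+_\sigma\big). \]
By (b) and Nakayama's lemma, $V$ is admissible and has the same set of $K$-types as $\bD_\sigma$. An element $u$ of the centre of $U(\g)$ acts on $\bD_\sigma/(t-1)\bD_\sigma$ as right multiplication by the scalar function $\nu\mapsto u(\lambda_\sigma+\nu)$. So $V$ has infinitesimal character $\lambda_\sigma$.

Let $Y$ be an irreducible subquotient of $V$, and choose $(\sigma',\nu')$ for $Y$ as in Theorem~\ref{th-vogan}(c). Then $\ell(\sigma')\ge r$, since $V$ has no $K$-type of level $<r$. Also $\lambda_{\sigma'}+\nu'$ is conjugate to $\lambda_\sigma$. This forces $\nu'$ to be real, with $\ell(\sigma')^2+\|\nu'\|^2=r^2$. Hence $\ell(\sigma')=r$. Since $e_{=r}V=e_\sigma V$, we get $\sigma'=\sigma$. Thus the $K$-types of $Y$ occur in $I_\sigma$. Every $K$-type of $V$ occurs in some such $Y$.
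\end{proof}

\subsection{The filtration by height}

Let $\kappa_1<\kappa_2<\cdots$ be the heights of the $K$-types, and let $f_k$ be the sum of the $e_\sigma$ with $\hgt(\sigma)=\kappa_k$. Let $\cF_k\cH$ be the ideal generated by $f_1,\dots,f_k$, with $\cF_0\cH=0$. Define $\cF_k\cH_z$ in the same way. These are the algebraic versions of the height filtrations in \cite{AC}.

\begin{theorem}\label{th-height}
For every $k\geq1$, the representations $\boldsymbol\pi_\sigma$ induce an isomorphism
\[ f_k(\cF_k\cH/\cF_{k-1}\cH)f_k\ \simeq\bigoplus_{\hgt(\sigma)=\kappa_k}B_\sigma[t]. \]
\end{theorem}

\begin{proof}
Fix $\sigma$ of height $\kappa_k$ and level $r$. We claim that
\[ (\cF_{k-1}\cH)e_\sigma=\cH^{<r}e_\sigma. \]
By Proposition~\ref{prop-standard}(c), $\bD_\sigma$ has no $K$-type of height $<\kappa_k$. This gives the inclusion from left to right.

For the converse we show that $\cH^{\le s}e_\sigma\subset\cF_{k-1}\cH$, by induction on the level $s<r$. We have
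\[ \cH^{\le s}e_\sigma=\cH^{<s}e_\sigma+\sum_{\ell(\sigma')=s}\cH e_{\sigma'}\cH e_\sigma. \]
The terms with $\hgt(\sigma')<\kappa_k$ lie in $\cF_{k-1}\cH$. Suppose $\hgt(\sigma')\ge\kappa_k$. Since $\sigma'\neq\sigma$, no element of $A(\sigma)$ occurs in $I_{\sigma'}$. Proposition~\ref{prop-standard}(c) gives $e_\sigma\bD_{\sigma'}=0$, that is, $e_\sigma\cH e_{\sigma'}\subset\cH^{<s}$. Applying $*$, we get $e_{\sigma'}\cH e_\sigma\subset\cH^{<s}$. So these terms lie in $\cH^{<s}e_\sigma$, and the claim follows.

Thus $(\cH/\cF_{k-1}\cH)e_\sigma=\bD_\sigma$. The only $K$-types of height $\kappa_k$ in $I_\sigma$ are those of $A(\sigma)$. Therefore $f_k\bD_\sigma=e_\sigma\bD_\sigma$, which $\boldsymbol\pi_\sigma$ identifies with $B_\sigma[t]$. Now sum over $\sigma$.
\end{proof}

Up to conventions for the induced families, this is the morphism of \cite[Theorem 1]{GE}. It is shown there to induce a homeomorphism of spectra.

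\section{The asymptotic algebra}\label{sec-asymptotic}

\subsection{Morita morphisms}

Following \cite{BN,AC}, a homomorphism $\phi\colon A\to A'$ is \emph{spectrum-preserving} if the preimage of each primitive ideal of $A'$ lies in exactly one primitive ideal of $A$, and if the resulting map $\Prim A'\to\Prim A$ is bijective. A homomorphism of filtered algebras is a \emph{stratified equivalence morphism} if it respects the filtrations and is spectrum-preserving on all successive subquotients.

\begin{definition}
A homomorphism $\phi\colon A\to A'$ is a \emph{Morita morphism} if there is an idempotent $e\in A$ such that $AeA=A$, $A'\phi(e)A'=A'$, and $\phi$ maps $eAe$ bijectively onto $\phi(e)A'\phi(e)$.
\end{definition}

This does not require $\phi$ to be injective outside the corner $eAe$.

\begin{lemma}\label{lem-morita}
Let $\phi$ be a Morita morphism, and suppose that $eAe$ is a finite module over a finitely generated central subalgebra. Then $\phi$ is spectrum-preserving, and the map $\Prim A'\to\Prim A$ is a homeomorphism.
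\end{lemma}

\begin{proof}
Since $AeA=A$, the standard correspondence $P\mapsto ePe$ is a bijection from $\Prim A$ to $\Prim eAe$. For an ideal $I$ of $A$, we have $I\subset P$ if and only if $eIe\subset ePe$: indeed $AIA\subset A(eIe)A$, and $P$ is prime. So this bijection is a homeomorphism. The same applies to $A'$ and $e'=\phi(e)$.

For $P'\in\Prim A'$, the ideal $e\phi^{-1}(P')e$ corresponds to $e'P'e'$ under the isomorphism of corners. It is therefore primitive in $eAe$, and hence maximal. So exactly one $P\in\Prim A$ contains $\phi^{-1}(P')$, namely the one with $\phi(ePe)=e'P'e'$.
\end{proof}

\subsection{Proof of Theorem A}

Define
\[ \cJ_\sigma=\bigoplus_{\gamma,\gamma'\in\widehat K}\Hom_{B_\sigma}(e_\gamma\Delta_\sigma,e_{\gamma'}\Delta_\sigma),\qquad\cJ=\bigoplus_\sigma\cJ_\sigma,\qquad\cF_k\cJ=\bigoplus_{\hgt(\sigma)\le\kappa_k}\cJ_\sigma. \]
Since $e_\sigma\Delta_\sigma=B_\sigma$, we have $e_\sigma\cJ_\sigma e_\sigma=B_\sigma$. By Proposition~\ref{prop-standard}(b), the identity of each $e_\gamma\Delta_\sigma$ factors through a finite power of $B_\sigma$. Hence $\cJ_\sigma e_\sigma\cJ_\sigma=\cJ_\sigma$. By \eqref{eq-skew}, $\cJ_\sigma$ is Morita equivalent to $\C[X_\sigma]\rtimes R_\sigma$.

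Fix isomorphisms $\bD_\sigma\simeq\Delta_\sigma[t]$ as in Proposition~\ref{prop-standard}(b). The left action of $\cH$ then gives morphisms $\cH\to\cJ_\sigma[t]$. An element of $\cH e_\gamma$ acts by zero on $\bD_\sigma$ unless $\ell(\sigma)\le\ell(\gamma)$, and this leaves finitely many $\sigma$. We obtain a morphism
\[ \Phi\colon\cH\longrightarrow\cJ[t]. \]
Its restriction to $\cH(K)$ is independent of $t$, and we denote idempotents of $\cH(K)$ and their images by the same letters.

By Proposition~\ref{prop-standard}(c), $\Phi_z$ maps $\cF_k\cH_z$ into $\cF_k\cJ$. Consider the induced morphism
\[ \cF_k\cH_z/\cF_{k-1}\cH_z\longrightarrow\bigoplus_{\hgt(\sigma)=\kappa_k}\cJ_\sigma. \]
The idempotent $f_k$ is full on the left by definition. Its image on the right is $\sum_\sigma e_\sigma$, which is also full. On the corners, the morphism is the specialization at $z$ of the isomorphism in Theorem~\ref{th-height}. It is therefore a Morita morphism, and Lemma~\ref{lem-morita} shows that it is spectrum-preserving. \qed

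\begin{remark}
Let $Y$ be an irreducible $\cH_z$-module whose lowest $K$-types have height $\kappa_k$. The parameter that $\Phi_z$ attaches to $Y$ is the simple $\bigoplus B_\sigma$-module $f_kY$. In the situation of Lemma~\ref{lem-mackey}, $f_k\varrho$ and $f_k\cM(\varrho)$ are the same subspace of $E_\sigma$, by multiplicity one. On both, $B_\sigma$ acts by evaluation at $\nu$. So the bijection defined by $\Phi_0$ and $\Phi_1$ extends $\cM$. By Lemma~\ref{lem-morita} it is a homeomorphism on each stratum, in agreement with \cite{GE}.
\end{remark}

\subsection{Proof of Theorem B}

We use Keller's localization theorem \cite{Ke} in the following form. Let $A$ be a unital algebra and $\epsilon\in A$ an idempotent. Suppose that the left module $A\epsilon A$ has a resolution by direct sums of summands of $A\epsilon$, so that $A\to A/A\epsilon A$ is a homological epimorphism. Then there is a long exact sequence, natural in $(A,\epsilon)$,
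\begin{equation}\label{eq-keller}
\cdots\to\HH_n(\epsilon A\epsilon)\to\HH_n(A)\to\HH_n(A/A\epsilon A)\to\HH_{n-1}(\epsilon A\epsilon)\to\cdots.
\end{equation}

Fix a level $r$, and take $A=e_{\le r}\cH_ze_{\le r}$ and $\epsilon=e_{<r}$. Then
\[ A\epsilon A=A\epsilon\ \oplus\bigoplus_{\ell(\sigma)=r}e_{\le r}\cH_z^{<r}e_\sigma. \]
Applying the exact functor $e_{\le r}$ to the resolutions in Proposition~\ref{prop-standard}(a) verifies the hypothesis. By Theorem~\ref{th-level}, $A/A\epsilon A=\bigoplus_{\ell(\sigma)=r}B_\sigma$.

Now take $A'=e_{\le r}\cJ e_{\le r}$. The ideal $A'\epsilon A'$ is the direct factor indexed by the $\sigma$ of level $<r$, so the hypothesis holds here too. The quotient is again $\bigoplus_{\ell(\sigma)=r}B_\sigma$, and $\Phi_z$ induces an isomorphism between the two quotients.

The algebras $\epsilon A\epsilon$ and $\epsilon A'\epsilon$ are the analogues of $A$ and $A'$ for the preceding level, or zero if $r$ is the smallest level. By \eqref{eq-keller}, the five lemma and induction on $r$, the map $\HH_*(A)\to\HH_*(A')$ is bijective for every $r$.

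The algebras $\cH_z$ and $\cJ$ are the increasing unions of these corners, and Hochschild homology commutes with such unions. Hence $\HH_*(\Phi_z)$ is bijective. Both algebras have local units, so the statements for cyclic and periodic cyclic homology follow \cite[Chapters 1, 2 and 5]{Lo}.

Finally, $\HH_*(\cJ)=\bigoplus_\sigma\HH_*(\C[X_\sigma]\rtimes R_\sigma)$ by Morita invariance. For a finite abelian group $R$ acting on a smooth affine variety $X$, we have $\HH_n(\C[X]\rtimes R)\simeq\bigoplus_{w\in R}\Omega^n(X^w)^R$; see \cite{Ni}. \qed

\section{Back to the Mackey embedding}\label{sec-cstar}

\subsection{Proof of Theorem C}

Let $\Upsilon_k\subset\Csr(G)$ and $\Upsilon_k^0\subset\Cs(G_0)$ be the annihilators of the irreducible representations whose lowest $K$-types have height $>\kappa_k$. The second pair of filtrations in \cite{AC} refines these according to the exact set of lowest $K$-types. We use two facts from \cite[\S\S1.3 and 2.4]{AC}.
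\begin{enumerate}[(i)]
\item The embedding $\alpha$ respects both pairs of filtrations, and $\cM$ matches the spectra of corresponding subquotients.
\item If $\pi=\cM(\varrho)$, then $\pi\circ\alpha\simeq\varrho\oplus\varrho'$, where $\varrho'$ is a direct sum of irreducible representations whose lowest $K$-types are strictly higher than those of $\pi$.
\end{enumerate}

Let $\phi\colon A\to A'$ be the morphism induced by $\alpha$ on a subquotient. By (i) and (ii), each $\pi\in\widehat{A'}$ satisfies $\pi\circ\phi\simeq\varrho\oplus0$ with $\varrho$ irreducible, and $\pi\mapsto\varrho$ is a bijection onto $\widehat A$. All irreducible representations of $A$ thus vanish on $\ker\phi$, so $\phi$ is injective.

Let $D$ be the closed span of $\phi(A)A'\phi(A)$, a hereditary subalgebra of $A'$ containing $\phi(A)$. No $\pi\in\widehat{A'}$ vanishes on $D$, so $D$ is full. The irreducible representations of $D$ are the restrictions of the $\pi\in\widehat{A'}$ to their essential subspaces for $D$. The essential subspace for $D$ equals that for $\phi(A)$, and it carries $\varrho$.

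The irreducible representations of $D$ therefore remain irreducible and pairwise inequivalent on $\phi(A)$. Now $D$ is liminal, because $\Csr(G)$ is. The Stone--Weierstrass theorem for such algebras \cite[\S11.1]{Di} gives $\phi(A)=D$. \qed

\begin{remark}
For the finer filtrations, the subquotients were already known to be abstractly Morita equivalent \cite{Af19}. Theorem~C says that $\alpha$ itself implements the equivalence, and that it does so for the coarser filtrations too.
\end{remark}

\subsection{Spectrum-preserving morphisms of $\Cs$-algebras}

The following answers the question in \cite[\S3]{AC}. It shows that Theorem~B of that paper is a formal consequence of its Theorem~A.

\begin{proposition}\label{prop-automatic}
If $\phi\colon A\to A'$ is a spectrum-preserving morphism of arbitrary $\Cs$-algebras, then the bijection $\Prim A'\to\Prim A$ is a homeomorphism.
\end{proposition}

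\begin{proof}
A closed ideal is the intersection of the primitive ideals containing it. So $\phi^{-1}(P')$ is itself primitive for every $P'\in\Prim A'$, and the bijection is $P'\mapsto\phi^{-1}(P')$. It is continuous, since $\phi^{-1}(P')\supset I$ is equivalent to $P'\supset\phi(I)$.

Let $I'$ be a closed ideal of $A'$, and let $P\in\Prim A$ contain $\phi^{-1}(I')$. The algebra $A/\phi^{-1}(I')$ embeds in $A'/I'$. By \cite[2.10.2]{Di}, an irreducible representation with kernel $P$ is contained in the restriction of an irreducible representation of $A'/I'$. The kernel $P'\supset I'$ of the latter satisfies $\phi^{-1}(P')\subset P$, hence $\phi^{-1}(P')=P$. Thus the bijection maps the closed set defined by $I'$ onto the closed set defined by $\phi^{-1}(I')$.
\end{proof}

\end{document}
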